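# The second phase transition for analytic potentials

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every real analytic potential and every irrational frequency $\alpha$, we prove Anderson localization for almost every phase at the energies where the Lyapunov exponent exceeds $\kappa\beta(\alpha)$. Here $\kappa$ is the acceleration and $\beta(\alpha)$ is the exponential rate of rational approximation. The constant $\kappa$ is optimal. Thus the transition from singular continuous to pure point spectrum always takes place between $\beta(\alpha)$ and $\kappa\beta(\alpha)$.

## 1. Main results

When the Lyapunov exponent is positive, the spectral type of a quasiperiodic operator is decided by a competition between hyperbolicity and near periodicity. The outcome is known for the cosine potential. In this paper we study this competition for an arbitrary analytic potential.

Let $V$ be real analytic and nonconstant on $\mathbb T=\mathbb R/\mathbb Z$, let $\alpha$ be irrational, and set
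$$(H_\theta u)(x)=u(x+1)+u(x-1)+V(\theta+x\alpha)u(x).$$
Let $L(z,y)$ be the Lyapunov exponent at energy $z$ on the line $\Im\theta=y$, and let $L(E)=L(E,0)$. Let $\Sigma_+$ be the part of the spectrum where $L>0$. On $\Sigma_+$ the acceleration $\kappa(E)=\frac1{2\pi}\partial_y^+L(E,0)$ is a positive integer [A]. If $q_n$ are the continued fraction denominators of $\alpha$, put
$$\beta=\beta(\alpha)=\limsup_{n\to\infty}\frac{\ln q_{n+1}}{q_n}.$$
*Anderson localization* on a set means pure point spectrum there, with exponentially decaying eigenfunctions.

Localization on $\Sigma_+$ for a.e. frequency is due to Bourgain and Goldstein [BG]. Large couplings at a fixed Diophantine frequency were treated in [E, CSZ, LWYZ]. The known nonperturbative results at a fixed frequency are as follows.

**Theorem 1.1.**

1. For all $\theta$, the spectrum in $\{0<L<\beta\}$ is purely singular continuous [AYZ, AJZ].
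2. For $V=2\lambda\cos2\pi\theta$ with $\ln\lambda>\beta$, Anderson localization holds for a.e. $\theta$ [J, AYZ, JL]. If $\ln\lambda=\beta>0$, both spectral types occur [AJZ].
3. For a.e. $\theta$, the spectrum in $\{\kappa=1,\ L>\beta\}$ is pure point [GJ1].
4. For Diophantine $\alpha$, Anderson localization holds on $\Sigma_+$ for all $\theta$ outside a set of Hausdorff dimension zero [GJ2].

Avila, Jitomirskaya and Zhou [AJZ, Remark 1.1] raised the problem of the transition for general analytic potentials. Theorem 1.1 gives no localization when $\beta>0$ and $\kappa\ge2$, however large $L$ is. We prove the following.

**Theorem 1.2.** For every $V$, every irrational $\alpha$ and a.e. $\theta$, the operator $H_\theta$ has Anderson localization on
$$\{E\in\Sigma_+:\ L(E)>\kappa(E)\beta(\alpha)\}.$$

This follows from a finer statement. A *turning point* of the convex function $L(z,\cdot)$ is a point where its slope jumps. Its multiplicity is the jump divided by $2\pi$.

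**Theorem 1.3.** Let $\beta<\infty$.

1. For Lebesgue a.e. $E\in\Sigma_+$, the turning points of $L(E+i\eta,\cdot)$ that tend to $0$ as $\eta\downarrow0$ are $\eta v_i+o(\eta)$, $1\le i\le2\kappa(E)$. Exactly $\kappa(E)$ of the $v_i$ are positive, and the others are negative.
2. Let $d(E)\le\kappa(E)$ be the largest number of equal $v_i$. For a.e. $\theta$, the null set excluded in (1) has zero spectral measure, and $H_\theta$ has Anderson localization on $\{E\in\Sigma_+:L(E)>d(E)\beta\}$.

**Remark 1.1.**

1. Theorem 1.2 is optimal for every $\kappa$ and every $0<\beta<\infty$. The potential $2\lambda\cos2\pi\kappa\theta$, $\lambda>1$, has acceleration $\kappa$ and gives the almost Mathieu operator with frequency $\kappa\alpha$. Choose $\alpha$ whose large partial quotients follow denominators divisible by $\kappa$. Then $\beta(\kappa\alpha)=\kappa\beta(\alpha)$, so the spectrum is singular continuous for $0<L<\kappa\beta$.
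2. Where $d(E)=1$, the transition is exactly at $L=\beta$, whatever the acceleration. Where $d(E)\ge2$, we do not determine the spectral type for $\beta\le L\le d(E)\beta$.
3. Theorem 1.2 contains Theorem 1.1(3). It also extends the a.e. phase form of Theorem 1.1(4) to all $\alpha$ with $\beta=0$.

At a typical energy, eigenfunctions can live near $2\kappa$ phases, which move with velocities $v_i$ as the energy varies. Resonances between different velocities are rare. Phases of equal velocity move rigidly, so their resonances cannot be removed by excluding energies. Our main step, Theorem 5.1, shows that the difference of two such phases is, at each scale, a torsion element of order at most $d$ modulo $\alpha\mathbb Z$. Resonant sites are therefore at least $q_n/d$ apart. The tunnelling amplitude $e^{-Lq_n/d}$ is then smaller than the detuning $1/q_{n+1}$ when $L>d\beta$.

The phases and their velocities were introduced for Diophantine $\alpha$ by Ge and Jitomirskaya [GJ2]. They separate two phases of equal velocity by colliding them with a phase of opposite velocity and using that eigenvalues cannot cross. Theorem 5.1(a) adapts this idea to all frequencies. Our counting of resonances and use of eigenvalue slopes are in the spirit of [J, GS]. The main new ingredients are the transport of phases across Liouville scales (Proposition 4.3) and the torsion statement, Theorem 5.1(b).

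## 2. Preliminaries

From now on $\beta<\infty$, so $\ln q_{n+1}\le Cq_n$. Fix a compact interval $\mathcal I$ on which $L>0$. Real energies lie in $\mathcal I$. Complex parameters $(z,\theta)$ are at distance $o(1)$ from $\mathcal I\times\mathbb T$, and $L$ stands for $L(\Re z)$.

### 2.1. Continued fractions

We have
$$\frac1{2q_{n+1}}\le\|q_n\alpha\|\le\frac1{q_{n+1}},\qquad \|k\alpha\|\ge\frac1{2q_n}\quad(0<|k|<q_n).\tag{2.1}$$
Dividing $k$ by $q_n$ with remainder gives
$$|k|\le\tfrac14q_{n+1},\quad \|k\alpha\|<\tfrac1{4q_n}\quad\Longrightarrow\quad q_n\mid k,\quad |k|\le2q_nq_{n+1}\|k\alpha\|.\tag{2.2}$$
By the Denjoy–Koksma inequality, $q_n$ consecutive points of an orbit visit an arc of length $\ell$ exactly $q_n\ell+O(1)$ times.

### 2.2. Transfer matrices

For an interval $J\subset\mathbb Z$, let $H_{\theta,J}$ be the Dirichlet restriction, $G_J=(H_{\theta,J}-z)^{-1}$, and $A_J$ the transfer matrix. Write $G=G_{\mathbb Z}$. Up to sign, the entries of $A_J$ are the Dirichlet determinants of $J$ with at most one site deleted at each end.

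The function $L(z,y)$ is continuous and is convex in $y$, with slopes in $2\pi\mathbb Z$. It is even in $y$ for real $z$ [A, AJS, BJ]. Uniformly in the parameters [F],
$$\|A_J\|\le e^{|J|L+o(N)},\qquad |J|\le N.\tag{2.3}$$
Suppose $H_{x+iy}-z$ is invertible for all real $x$. Then the cocycle is uniformly hyperbolic, $L$ is locally affine in $y$ and harmonic in $z$, and [A]
$$dL=\Re\int_{\mathbb T}G(0,0)\,\big(iV'(x+iy)\,dy-dz\big)\,dx.\tag{2.4}$$
For $\Im z>0$ the slope at $y=0$ is zero, since the Weyl function takes values in a half-plane.

For a solution $u$, write $U(x)=(u(x),u(x-1))$. If $U(x)=A_1U(a)$ and $U(b)=A_2U(x)$, then
$$\|A_2A_1\|\,|U(x)|\le\|A_2\|\,|U(a)|+\|A_1\|\,|U(b)|\tag{2.5}$$
(compare [GJ2, Lemma 3.1]). To see this, apply the identity $\det(p,p')U=\det(U,p')p+\det(p,U)p'$ with $p=A_2^{-1}w$ and $p'=A_1v$, where $v,w$ are unit vectors.

### 2.3. Modes and walls

A *$\rho$-mode* at $(z,\theta)$ is a finitely supported $u\ne0$ with $\|(H_\theta-z)u\|\le\rho\|u\|$. Its *slope* is $\langle u,V'u\rangle/\|u\|^2$, where $V'=\partial_\theta H_\theta$.

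The Wronskian of two unit $\rho$-modes is $O(\rho)$. Hence, if two orthonormal $\rho$-modes have $9/10$ of their mass in one interval of length $N$, then
$$\rho\ge e^{-CN}.\tag{2.6}$$

**Lemma 2.1.** There are $m,c,C$ such that the following holds for any fixed small $\epsilon,\gamma>0$, large $n$, and $\epsilon q_n\le N\le q_n$.

(i) Let $N\le q_n/8$. Among any $m+1$ real phases carrying $e^{-\gamma N}$-modes at energy $E$, supported in $[-N,N]$, two satisfy $\|\theta-\theta'-j\alpha\|\le e^{-c\gamma N}$ with $|j|\le N$.

(ii) Suppose an interval $J$ of length $N$ supports no $e^{-\gamma N}$-mode. After deleting at most one site at each end, $|G_J(x,y)|\le e^{-L|x-y|+C\sqrt\gamma N}$.

*Proof.* Let $g=\frac1{N'}\ln\|A_{[1,N']}\|$ with $N'\asymp q_n$. It is subharmonic and bounded on a fixed strip. So near $\mathbb T$,
$$g(\theta)=\int\ln|2\sin\pi(\theta-\zeta)|\,d\mu(\zeta)+h(\theta),$$
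where the mass of $\mu$ and the Lipschitz norm of $h$ are bounded. The horizontal means of $g$ near $\mathbb T$ are at least $L-o(1)$.

Let $P\le q_n$ with $P\asymp q_n$. Suppose the points $\theta_i+j\alpha$, for $1\le i\le p$ and $0\le j<P$, are $\varrho_1$-separated. Let $g_i$ be the mean of $g$ over the circles of radius $\varrho$ about the points with index $i$. Then
$$\sum_{i\le p}(L-g_i)\le\frac CP\Big(\ln\frac1\varrho+p\ln\frac1{\varrho_1}\Big)+o(1).\tag{2.7}$$
Indeed, fix $\zeta$ and $i$, and sum the circle means of the kernel over $j$. The nearest point contributes at least $\ln\varrho-C$, and at least $\ln\varrho_1-C$ for all but one $i$. By (2.1), the other points within $\delta$ of $\zeta$ contribute at least $-Cq_n\delta\ln(1/\delta)$. Unique ergodicity handles the remaining points. Integrate in $\mu$ and let $\delta\to0$.

For (i), take $N'=4N$, $P=N$, $\varrho=e^{-\gamma N}$ and $\varrho_1=e^{-c\gamma N}$. By Cramer's rule and (2.3), a $C\varrho$-mode inside $[1,N']$ forces $g\le L-\gamma/4+o(1)$. Each given phase yields $N$ consecutive translates on whose circles this bound holds. For $p$ separated phases, (2.7) gives $p\gamma/4\le C\gamma+Cpc\gamma+o(1)$. This bounds $p$ when $c$ is small.

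For (ii), suppose $A_J=A_2A_1$ with $\|A_2\|\|A_1\|=K\|A_J\|$ and $K$ large. Then $\|A_i\|\ge K^{1/2}$. The most expanded image direction of $A_1$ is within $C/K$ of the most contracted direction of $A_2$. Gluing the two corresponding solutions gives a $CK^{-1/2}$-mode.

Thus $K\le Ce^{2\gamma N}$ for every splitting, throughout the disc of radius $e^{-3\gamma N}$ about $\theta$. On that disc $\|\partial_\theta A_J\|\le CNe^{2\gamma N}\|A_J\|$, so $\|A_J\|$ varies by a bounded factor. Apply (2.7) with $p=1$, $P=\sqrt\gamma N$ and $\varrho=\varrho_1=e^{-3\gamma N}$, and use $|g(\theta+\alpha)-g(\theta)|\le C/N$. We get $\|A_J\|\ge e^{(L-C\sqrt\gamma)N}$. Cramer's rule finishes the proof. ∎

For small $\rho$, define $l=l(\rho)$ and $B(\rho)$ by
$$q_l\le C_0\ln\frac1\rho<q_{l+1},\qquad B(\rho)=C\ln\frac{q_{l+1}}\rho+q_{l+1}e^{-cq_l}.$$
Here $C_0\gg C$, so $B(\rho)\le q_{l+1}/4$. Up to a constant factor, $B$ increases as $\rho$ decreases.

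An interval $W$ is a *$\rho$-wall* at real parameters $(E,\theta)$ if, for all complex parameters within $\rho^{1/2}$ of them,
$$\|G_W\|\le\rho^{-1/50},\qquad |G_W(x,y)|\le(\rho/q_{l+1})^{1000}\quad\text{for }|x-y|\ge|W|/3.$$

**Lemma 2.2.** For suitable constants, every interval of length $B(\rho)$ contains a $\rho$-wall.

*Proof.* Take $N=q_l/C_0$ and $\gamma$ small. Call $x$ bad if $[x-N,x+N]$ supports an $e^{-\gamma N}$-mode. By Lemma 2.1(i), the bad sites lie within $N$ of $m$ sets of the form $\{x:\|\theta+x\alpha-\vartheta_i\|\le e^{-c\gamma N}\}$. By (2.2), inside an interval of length $q_{l+1}/4$ each such set has diameter at most $4q_lq_{l+1}e^{-c\gamma N}$.

So our interval contains a stretch without bad sites whose length is a large multiple of $\ln(q_{l+1}/\rho)$. Cover it by intervals from Lemma 2.1(ii), and let the first and last of them fix its endpoints. Iterating the resolvent identity gives $|G_W(x,y)|\le\rho^{-1/100}e^{-c|x-y|}$. A Neumann series gives the stability. ∎

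A *$\rho$-window* is an interval that begins and ends with $\rho$-walls. The Poisson formula on the walls has two consequences.

- Cutting any $u$ at the midpoints of disjoint walls gives pieces $u_i$ with
$$\Big(\sum_i\|(H_\theta-z)u_i\|^2\Big)^{1/2}\le C\rho^{-1/50}\|(H_\theta-z)u\|+\rho^{999}\|u\|.\tag{2.8}$$
- For $u$ supported in a window $I$,
$$\|(H_\theta-z)u\|\le C\rho^{-1/50}\|(H_{\theta,I}-z)u\|+\rho^{999}\|u\|.\tag{2.9}$$

**Lemma 2.3.** Let $q=q_n$. Suppose $|J|\asymp q$, $|J|\le q$, and $J$ supports no $q^{-200}$-mode.

(i) After deleting at most one site at each end, $|G_J(x,y)|\le e^{-L|x-y|+o(q)}$.

(ii) Suppose one end of $J$ is a $1/q$-wall, and a solution $u$ satisfies the Dirichlet condition there. If $a$ is the other end, then $|U(x)|\le e^{-c|x-a|+o(q)}|U(a)|$ on $J$.

*Proof.* Part (i) is Lemma 2.1(ii) with $\gamma\to0$. For (ii), let $|x-a|\asymp q$ and cut $u$ midway between $a$ and $x$. By (i), the cutting error is at most $e^{-c|x-a|}\max|u|$. The outer piece is not a $q^{-200}$-mode, so (2.9) bounds its norm by $q^{300}$ times this error. In particular the maximum is attained within $o(q)$ of $a$. ∎

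## 3. Slopes

Fix $\rho_n=e^{-q_n/C_1}$, with $C_1$ so large that $B(\rho_n)\le q_n/100$.

**Lemma 3.1.** Fix a small $\gamma_0>0$. There are sets $\mathcal B_n\subset\mathbb T$ and $\mathcal E_n\subset\mathcal I$ with summable measures such that the following hold whenever $\theta\notin\mathcal B_n$ or $E\notin\mathcal E_n$.

$(S_n)$ For $\rho\le q_n^{-100}$ and $J\subset[-q_n^2,q_n^2]$, the slopes of all unit vectors with $\|(H_{\theta,J}-E)u\|\le\rho$ differ by at most $\rho^{1/10}$.

$(N_n)$ Every $e^{-20\gamma_0q_n}$-mode supported in $[-q_n/8,q_n/8]$ has slope of modulus at least $e^{-\gamma_0q_n}$.

*Proof.* Write $q=q_n$. Let $e_1<e_2<\dots$ and $\psi_i$ be the eigenvalues and eigenvectors of $H_{\theta,J}$. Second order perturbation theory gives
$$\sum_{i\le k}e_i''=\sum_{i\le k}\langle\psi_i,V''\psi_i\rangle-2\sum_{i\le k<j}\frac{|V'_{ij}|^2}{e_j-e_i}.$$
Integrating over $\mathbb T$ bounds the integral of the last sum by $C|J|$. Hence also $\int|e_i''|\le C|J|$. For $g=e_j-e_i>0$ we have $\int_{g\le\eta}g'^2=-\int\min(g,\eta)g''$. Therefore
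$$\int_{g\le\eta}\big(g'^2+|V'_{ij}|^2\big)\le C|J|\eta.$$
Outside a set of phases of measure $C|J|^3\eta^{1/2}$, the compression of $V'$ to any spectral interval of length $\eta$ is thus within $|J|\eta^{1/4}$ of a scalar.

Take $\eta\asymp\rho^{1/2}$, and sum over $J$ and dyadic $\rho$. This gives $(S_n)$ outside a set of phases of measure $O(q^{-15})$, even with $4\rho$ and $\frac14\rho^{1/10}$ in place of $\rho$ and $\rho^{1/10}$. If $(S_n)$ fails at $(E,\theta)$, this stronger form fails at $E$ on an arc of phases of length $c\rho$. For each phase, a failure concerns energies of total measure at most $Cq^2\rho$. By Fubini's theorem, the bad energies have measure $O(q^{-13})$.

Now let $\eta=e^{-\gamma_0q}$. If $(S_n)$ holds and $(N_n)$ fails, then $E$ is within $\eta$ of an eigenvalue on $[-q,q]$ with $|e_i'|\le2\eta$. Replace $V$ by its Fourier truncation of degree $q^4$. Since the gaps are at least $e^{-Cq}$, this changes $e_i$ and $e_i'$ by $o(\eta)$. The set $\{|e_i'|\le3\eta\}$ then has at most $q^C$ components [M]. So these energies are covered by $q^C$ intervals of length $C\eta$. By Lemma 2.1(i), the corresponding phases have measure at most $q^C\eta^c$. ∎

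**Lemma 3.2.** Suppose $(S_n)$ holds at $(E,\theta)$ for $n\ge n_0$. For every $k\ge1$ there is $c>0$ such that, for small $\rho$, the slopes of all $\rho$-modes supported in $[-kB(\rho^k),kB(\rho^k)]$ differ by at most $\rho^c$.

*Proof.* Let $l=l(\rho^k)$. If $\rho\le q_{l+1}^{-100}$, apply $(S_{l+1})$. Otherwise $\ln(1/\rho)\asymp\ln q_{l+1}\asymp q_l$.

In that case, cut the mode at walls with parameter $e^{-q_l/(2kC_0)}\ge\rho^{1/2}$. The pieces have length at most $3q_l$. By (2.8), all but an exponentially small fraction of the mass lies in pieces that are $e^{-cq_l}$-modes. Translation by a multiple of $q_l$ brings each piece into $[-q_l^2,q_l^2]$ and changes the phase by at most $e^{-cq_l}$. Apply $(S_l)$. The slope of the mode is the weighted mean of the slopes of its pieces. ∎

This lemma does not use $(N_n)$. We now fix $\gamma_0$ so that $e^{-20\gamma_0q_n}\gg\rho_n^c$, where $c$ is the exponent for $k=20$.

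The next fact is proved in [GJ2] for $\beta=0$ and in [GJ1] for acceleration one. We need it in general.

**Proposition 3.3.** The density of states measure is absolutely continuous on $\mathcal I$.

*Proof.* Let $\mu_\theta$ be the spectral measure of $\delta_0$, and let $d\nu=d\mu_\theta(E)\,d\theta$. For $\nu$-a.e. $(\theta,E)$ we have $\theta\notin\mathcal B_n$ for large $n$, and Schnol's theorem gives a nonzero solution with $|u(x)|\le C(1+|x|)$.

Cutting $u$ at $\rho$-walls on both sides of $0$ gives a $\rho$-mode. By Lemma 3.2, its slope converges as $\rho\to0$, with error $O(\rho^c)$. By $(N_n)$ for one large $n$, the limit is nonzero. Hence $\nu$ is carried by countably many sets $\mathcal G$ with the following property. For all $n\ge n_0$, $(S_n)$ holds and there is a $\rho_n$-mode in $[-q_n/20,q_n/20]$ with slope of modulus at least $\delta$.

Let $Z$ be an interval of length $\eta=\rho_n^3$ centred at $E$. Choose $J$ of length $q_n-O(1)$ whose Dirichlet determinant at $E$ has modulus at least $ce^{|J|L}$ for some phase. By (2.3) and Jensen's formula, this determinant has at most $C|J|$ real zeros in $\theta$ at each energy within $\rho_n$ of $E$.

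Let $\Theta$ be the set of phases at which all eigenvalues of $H_{\theta,J}$ within $\rho_n$ of $E$ satisfy $|e_i'|\ge\delta/2$. Let $x$ be in the middle third of $J$. If $(\theta+x\alpha,E')\in\mathcal G$ with $E'\in Z$, then $\theta\in\Theta$ by $(S_n)$. The walls give $G(x,x)=G_J(x,x)+O(\eta)$ at $z=E+i\eta$. Averaging over $x$,
$$\nu(\mathcal G\cap(\mathbb T\times Z))\le\frac C{|J|}\int_\Theta\sum_i\frac{\eta^2}{(e_i-E)^2+\eta^2}\,d\theta+C\eta^2\le\frac{C\eta}\delta .$$
Here we changed variables $\theta\mapsto e_i$ where $|e_i-E|\le\rho_n$. The other eigenvalues contribute at most $C\eta^2/\rho_n^2$. So the projection of $\nu|_{\mathcal G}$ has bounded density. ∎

We may therefore discard Lebesgue null sets of energies. Let $E\in\Sigma_+\cap\mathcal I$ satisfy $E\notin\mathcal E_n$ for $n\ge n_0$. Then Lemma 3.2 applies at every phase, hence to intervals in any position.

Call a $\rho$-mode *short* if its support has diameter at most $3B(\rho)$. By (2.8), every $\rho$-mode has a piece that is a short $\rho^{9/10}$-mode.

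**Lemma 3.4.** There is a set $\mathcal S(E)$ of at most $m$ reals, all of modulus at least $\delta(n_0)>0$, such that the following hold for small $\rho$ and any short $\rho$-mode $u$ at a real phase.

(i) The slope of $u$ is within $\rho^c$ of some $s\in\mathcal S(E)$, which we call its *type*.

(ii) For small $\rho'\ge\rho^{1/2}$, some piece of $u$ is a short $\rho'$-mode of the same type.

(iii) For $\rho'<\rho$, there is a short $\rho'$-mode of the same type at a phase within $C\rho$. It lies within distance $C\ln(1/\rho')+o(q_{l(\rho')+1})$ of $u$.

*Proof.* By (2.8), some piece of $u$ is a short $\rho^{1/2}$-mode. By Lemma 3.2, passing to it changes the slope by at most $\rho^c$. Iterate until the precision is about $\rho_{n_1}$, for a fixed large $n_1$. Then $(N_{n_1})$ bounds all slopes away from zero.

In the other direction, put $u$ in a $\rho$-window. The window has an eigenvalue within $\rho$ of $E$. While the phase moves by $O(\rho)$, (2.9) and Lemma 3.2 show that the derivative of this eigenvalue stays within $\rho^c$ of the slope of $u$. So the eigenvalue reaches $E$. A piece of its eigenvector is then a short $\rho^2$-mode.

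Iterating gives a Cauchy sequence of slopes. Let $\mathcal S(E)$ be the set of all limits so obtained. The displacement is at most $C\sum_kB(\rho^{2^k})$, and each value of $l$ occurs $O(q_l)$ times in this sum. This gives the bound in (iii). Finally, Lemma 2.1(i) and $(S_n)$ give $\#\mathcal S(E)\le m$. ∎

By Lusin's theorem, we may restrict to a compact set $K$ on which $n_0$ and $\#\mathcal S(E)$ are constant and $\mathcal S(E)$ is continuous.

**Lemma 3.5.** Fix $R$. Let $E\in K$, let $\eta$ be small, and let $|z-E|,|\Im\theta|\le R\eta$. Suppose $(z,\theta)$ carries an $\eta^2$-mode $u$. Then for some $s\in\mathcal S(E)$,
$$\theta=\vartheta+(z-E)/s+O(\eta^{1+c}),$$
where $\vartheta$ is real and $(E,\vartheta)$ carries a short $\eta^2$-mode of type $s$ within distance $CB(\eta^2)$ of $u$. If $u$ is short, its slope is $s+O(\eta^c)$.

*Proof.* Cut $u$ at $\eta$-walls for $(E,\Re\theta)$. Take a normalized piece $w$ that is an $\eta^{3/2}$-mode, and put it in a window $I$. Let $P$ be the spectral projection of $H_{\Re\theta,I}$ onto $[E-\eta^{2/3},E+\eta^{2/3}]$. Then $\|(1-P)w\|\le C\eta^{1/3}$. By (2.9) and Lemmas 3.2 and 3.4, $PV'P=sP+O(\eta^c)$. Hence
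$$(H_{\Re\theta,I}+is\,\Im\theta-z)Pw=O(\eta^{1+c}).$$
So $H_{\Re\theta,I}$ has an eigenvalue $z-is\,\Im\theta+O(\eta^{1+c})$. Move the real phase until this eigenvalue equals $E$, and call the resulting phase $\vartheta$. ∎

## 4. Sheets

By Egorov's theorem, choose a compact $K'\subset K$, of nearly full measure in $K$, at whose points $K$ has density one uniformly. Fix a density point $E_0\in K'$ of $K'$. It suffices to prove Theorem 1.3 at such energies. Near $E_0$ we label types by the elements of $\mathcal S(E_0)$.

Write $q=q_n$ and let $n\to\infty$ along an arbitrary nonprincipal ultrafilter. This only replaces repeated passage to subsequences. All objects may depend on $n$. A statement proved for all sequences of objects holds uniformly, as one sees by taking the worst sequence. A quantity is *negligible* if it is $O(e^{-cq})$ for some $c>0$. Otherwise its modulus is at least $e^{-o(q)}$. Write
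$$\theta\sim\theta'\quad\text{if}\quad\theta-\theta'=j\alpha+o(1/q)\ \text{ with }\ j=o(q).$$

We define two lengths $r$ and $\Delta$.

- *Case A:* $q_{n-k}\asymp q$ for every fixed $k$. Put $r=\Delta=1/q$.
- *Case B:* otherwise, let $\bar q$ be the first of $q_{n-1},q_{n-2},\dots$ that is $o(q)$. Put $r=1/\bar q$ and $\Delta=\|\bar q\alpha\|\asymp1/q$.

All energies $E$ in this section lie in $K$ and satisfy $E-E_0=O(r)$.

### 4.1. Roots, lines and states

A *root* at $E$ is a real phase carrying a $q^{-150}$-mode supported in $[-o(q),o(q)]$. It has a type, by Lemma 3.4 and $(S_n)$.

There are finitely many roots modulo $\sim$. Indeed, by Lemma 3.4(iii) we can improve the precision to $e^{-\epsilon q}$, with support $O(\epsilon q)$, while moving the phase by $o(1/q)$. Lemma 2.1(i) then applies for every small $\epsilon$.

Let $\eta=r$ or $\eta=1/q$. Consider an $\eta^2$-mode at a point $(z,\theta)$ within $O(\eta)$ of $\{E\}\times\mathbb T$. By Lemmas 3.5 and 3.4(iii), there are a site $x$ within $o(q)$ of its support and a root $\vartheta$ at $E$, of some type $s$, such that
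$$\theta+x\alpha=\vartheta+(z-E)/s+o(\eta).\tag{4.1}$$
We say that $(z,\theta)$ is near a *line* of slope $s$ and *position* $x$.

For small $\epsilon$, (2.1) and (2.2) show that $j\alpha=o(r)$ with $|j|\le\epsilon q$ forces $j=o(q)$. Since there are finitely many roots, we can choose a small $\epsilon_0$ such that, for roots $\vartheta,\vartheta'$ at $E_0$ of the same type,
$$\vartheta-\vartheta'=j\alpha+o(r),\quad |j|\le4\epsilon_0q\quad\Longrightarrow\quad j=o(q).\tag{4.2}$$
By (4.1) and Lemma 3.4(ii), the same holds at every $E$ under consideration.

A *state* at $E$ is a real phase $\theta$ together with a unit $e^{-c\epsilon_0q}$-mode $\psi$ satisfying $|\psi(x)|\le e^{-c|x|+o(q)}$. A *sheet* is a class of phases of states, modulo negligible errors and translations by $j\alpha$ with $j=o(q)$. By Lemma 2.1(i), there are at most $m$ sheets.

**Lemma 4.1.**

(i) Suppose $(E,\theta)$ carries a $\rho$-mode with $\rho\le q^{-150}$, supported in $[-\epsilon_0q/2,\epsilon_0q/2]$. Then, for some $|x|\le\epsilon_0q$, the phase $\theta+x\alpha$ is within $C\rho$ of the phase of a state of the same type.

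(ii) Two states with negligibly close phases have proportional vectors, up to a negligible error.

(iii) A state of type $s$ continues holomorphically to approximate eigenpairs $(\theta(z),\psi(z))$ on a disc of radius $e^{-o(q)}$ about $E$. The difference $\theta'(E)-1/s(E)$ is negligible, where $s(E)\in\mathcal S(E)$ is the element near $s$.

*Proof.* Take a $1/q$-window $I$ with ends at $\pm\epsilon_0q+o(q)$. By $(S_n)$, its eigenvalue near $E$ reaches $E$ after a change of phase $O(\rho)$. At the new phase all $q^{-200}$-modes in $I$ have one type. By (4.2), their short pieces lie within $o(q)$ of one site. Lemma 2.3(ii) now gives (i).

Part (ii) follows from (2.6). It shows that the other eigenvalues of $H_{\theta,I}$ are at distance at least $e^{-o(q)}$. Analytic perturbation theory in $I$ and Lemma 3.4(i) give (iii). ∎

### 4.2. Transport

For large $R'$, let
$$\Omega=\{z:\ \operatorname{dist}(\Re z,K)<\Im z,\ |z-E_0|<R'r\}.$$
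Apply Lemma 3.5 at the nearest point of $K$, with $\eta=\Im z$. It shows that $\|G\|\le(\Im z)^{-2}$ whenever $\Im\theta/\Im z$ is bounded and is not within $o(1)$ of some $1/s$. This remains true if we enlarge the cones in the definition of $\Omega$.

Let $\oint_s$ denote $\frac1{2\pi i}$ times the integral in $\theta$ over the boundary of a strip in $\mathbb C/\mathbb Z$ about $\Im\theta=\Im z/s$. We choose its width to be $o(\Im z)$, but large enough for the bound on $G$ to hold on the boundary.

**Lemma 4.2.** Let $\eta=e^{-\gamma q}$ with $\gamma$ small, and let $|z-E-i\eta|\le\eta/2$. Let $\phi$ be periodic, holomorphic and bounded by $e^{o(q)}$ on the strip. Then
$$\oint_s\phi\,G(0,0)\,d\theta=\sum_u\sum_x\frac{\psi_u(x;z)^2}{\sum_y(V'\psi_u^2)(y;z)}\,\phi(\theta_u(z)+x\alpha)+O(\eta^{10}),$$
where $u$ runs over the sheets of type $s$ at $E$.

*Proof.* Consider the points $\theta_u+x\alpha$, $|x|\le\epsilon_0q$, for all sheets $u$. They are $e^{-o(q)}$-separated, by (4.2) and $(S_n)$. Divide $\mathbb T$ into arcs of length about $\eta^{2/3}$ whose endpoints are $\eta^{3/4}$-far from these points. For each arc choose an $\eta$-window $I$ about $0$, of length at most $3B(\eta)\le\epsilon_0q/4$.

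On the boundary of the rectangle over an arc we have $\|G_I\|\le\eta^{-3}$. This follows from (2.9), using Lemma 3.5 on the horizontal sides and Lemma 4.1(i) on the vertical sides. By the decay across the walls, $G_I(0,0)=G(0,0)+O(\eta^{20})$ on the horizontal sides. The contributions of adjacent vertical sides cancel with the same accuracy.

It remains to sum the residues of $\phi\,G_I(0,0)$. By Lemma 4.1, over each arc $H_{\theta,I}$ has at most one eigenvalue within $\eta^{1/2}$ of $E$. It is present when the corresponding translate of a state is centred between the walls. Perturbation theory then identifies its pole and residue with the stated ones, up to $O(\eta^{20})$. Translates centred outside the walls have size $O(\eta^{20})$ at $0$. ∎

Take $\phi=V'$. By (2.4), the total multiplicity $d_s$ of the turning points in the strip equals the number of sheets of type $s$. Being a continuous integer function of $z$, it is independent of $E$ and $n$.

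The slope of $L(E_0+i\eta,\cdot)$ is zero at $y=0$. For large $R$, Lemma 3.5 shows that uniform hyperbolicity at $y=\pm R\eta$ persists as $z$ moves from $E_0+i\eta$ to $E_0$. So the slopes there are $\pm2\pi\kappa(E_0)$, and
$$\sum_{s>0}d_s=\sum_{s<0}d_s=\kappa(E_0).\tag{4.3}$$
This proves **Theorem 1.3(1)**. The velocities are the numbers $1/s$, and $d(E_0)=\max_sd_s$.

Define a holomorphic function $\Phi_s$ on $\Omega$ by $d_s\Phi_s'=\oint_sG(0,0)\,d\theta$. By (2.4), we can normalize it so that $\Im\Phi_s$ is the height at which the two affine pieces of $L(z,\cdot)$ adjacent to the strip meet. By convexity, $\Im\Phi_s=\Im z/s+o(\Im z)$. Hence $\Phi_s'=1/s+o(1)$, and $\Phi_s$ has real boundary values on $K$. Extend these by linear interpolation.

For a sheet $u$ at $E_0$, with phase $\theta_u$ and type $s_u$, put
$$\Theta_u(E)=\theta_u+\Phi_{s_u}(E)-\Phi_{s_u}(E_0).$$

**Proposition 4.3.** Let $E_1\in K'$ with $|E_1-E_0|\le Rr$. The sheets at $E_1$ are exactly the $\Theta_u(E_1)$, up to errors $O(e^{-cq})$ with $c$ independent of $R$.

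*Proof.* Fix a sheet $a$ at $E_0$, of type $s$, and put $\xi=\theta-\theta_a-\Phi_s(z)+\Phi_s(E_0)$. Let $w$ be the convolution of $\mathbf 1_{[-\delta r,\delta r]}$ with the Gaussian of variance $r^2/q$. For $\Im\xi=o(r)$ we have $|w|\le e^{o(q)}$. Up to negligible errors, $w=1$ for $|\Re\xi|\le\delta r/2$ and $w=0$ for $|\Re\xi|\ge2\delta r$.

Let $\chi=[-2\epsilon q,2\epsilon q]$ in Case A and $\chi=[0,\bar q)$ in Case B. For $0\le k\le m$, set
$$\varphi_k(\xi)=w(\xi)e^{2\pi ik\xi/\Delta},\qquad \phi_k=\sum_{y\in\chi}\sum_{j\in\mathbb Z}\varphi_k(\xi-y\alpha+j),\qquad \pi_k(z)=\oint_s\phi_kV'G(0,0)\,d\theta .$$
Then $\pi_k$ is holomorphic on $\Omega$, and $|\pi_k'|\le e^{o(q)}(\Im z)^{-3}$.

Call a sheet $u$ of type $s$ at $E$ *aligned* if it has a representative with $\xi_u=o(r)$. By (4.1), the numbers $\xi_u$ at $E$ agree with those at $E_0$ up to $o(r)$ and translations by $j\alpha$, $j=o(q)$. So we can choose $\delta$ and $\epsilon$, depending only on $E_0$, such that the following holds for all $|x|\le\epsilon q$.

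- If $u$ is not aligned, none of the points $\xi_u+(x-y)\alpha$, $y\in\chi$, is within $2\delta r$ of $\mathbb Z$.
- If $u$ is aligned, exactly one of them is. Reduced modulo $1$, it has modulus at most $\delta r/2$ and is congruent to $\xi_u$ modulo $\Delta$.

The relevant index is $y=x$ in Case A and $y\equiv x\pmod{\bar q}$ in Case B. Thus $\phi_k$ is essentially constant along the orbit of each sheet, and the weights in Lemma 4.2 sum to one. For small $\gamma$ and $|z-E-i\eta|\le\eta/2$ we obtain
$$\pi_k(z)=\sum_{u\text{ aligned}}e^{2\pi ik\xi_u(z)/\Delta}+O(\eta^9).\tag{4.4}$$
Lemma 4.2 with $\phi=1$ shows that $\Phi_s'$ is the mean of the $\theta_u'(z)$, up to $O(\eta^{10})$. By Lemma 4.1(iii), $\xi_u'(z)=O(\eta^{9/10})$. Hence $|\pi_k'(E+i\eta)|\le\eta^{1/2}$ for $E\in K$.

Join $E_0$ to $E_1$ in $\Omega$ by going up to height $2Rr$, across, and down. Along this path the harmonic measure of $\partial\Omega\setminus K$ is below $1/20$ if $R'\gg R$. Indeed, the Poisson integral of $\mathbf 1_{\mathbb R\setminus K}$ is at least $1/2$ on the slanted sides. It is $o(1)$ on the path, by the choice of $K'$.

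The two-constants theorem in $\Omega+i\eta$ now gives $|\pi_k'|\le\eta^{1/4}$ on the shifted path. So the power sums (4.4) agree at $E_0$ and $E_1$ up to negligible errors. By Newton's identities, the aligned $\xi_u$ agree modulo $\Delta$, up to negligible errors. They are $o(r)$, so the multiple of $\Delta$ is zero in Case A and is a translation by $j\alpha$, $j=o(q)$, in Case B. Finally, every sheet at $E_1$ is aligned with some $a$, by (4.1). ∎

### 4.3. Collisions

A *collision* on a sheet $a$ is an energy $E_1\in K'$ such that $E_1-E_0=O(r)$ and $K'$ has density $1-o(1)$ in $[E_1-1/q,E_1+1/q]$. The *lines through it* are the pairs $(u,j)$, $|j|<q/4$, with
$$\Theta_u(E_1)-j\alpha=\Theta_a(E_1)+o(1/q).$$
The line $(u,j)$ has slope $s_u$ and position $j$.

**Lemma 4.4.** Fix a small $\epsilon_1>0$ and a sheet $a$.

(i) Let $e$ be a sheet of another type. There is a collision on $a$ with a line $(e,j)$, $|j|\le\epsilon_1q$, such that no line of slope different from $s_e$ through it has position $j+o(q)$.

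(ii) There are a collision on $a$ and $0<x<x'<\epsilon_1q$, with $x\asymp x'-x\asymp q$, with two properties. No line through the collision has $|j|$ within $o(q)$ of $[x,x']$. Among the lines with $|j|\le x$, the number with slope below $s_a$ differs from the number with slope above $s_a$.

*Proof.* Write $v_u=1/s_u$. A *crossing* is a solution $E\in[E_0,E_0+Rr]$ of $\Theta_e(E)-\Theta_a(E)=j\alpha$, with $s_e\ne s_a$ and $|j|\le\epsilon_1q$. For fixed $e$, the crossings are $c/q$-separated. By the Denjoy–Koksma inequality, for fixed $\epsilon\le\epsilon_1$ and $R\to\infty$, the number of those with $|j|\le\epsilon q$ is
$$(2+o(1))\,\epsilon qRr\,|v_e-v_a|.\tag{4.5}$$
Divide the energy interval into cells of length $\asymp1/q$ whose endpoints are $c/q$-far from all crossings. Each cell contains $O(1)$ crossings. Near all but $o(qr)$ cells, $K'$ has density $1-o(1)$. Every crossing in such a cell is within $o(1/q)$ of a collision.

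For (i), discard also the cells near an energy where $e$ meets a sheet of another type at relative position at most $\epsilon'q$. For small $\epsilon'$ there are $O(\epsilon'qRr+1)$ such cells. By (4.5), some crossing remains if $R$ is large.

For (ii), assume $s_a>0$; the other case is symmetric. Give a crossing the weight $\operatorname{sgn}(s_a-s_e)(\epsilon_1-|j|/q)$. By (4.3),
$$\sum_e\operatorname{sgn}(s_a-s_e)|v_e-v_a|=\sum_e\big(|v_e|-v_a\operatorname{sgn}v_e\big)=\sum_e|v_e|>0 .$$
So, by (4.5), the mean weight of a crossing is bounded below. Some retained cell, and hence some collision, has total weight bounded below. This total is the integral, over $x/q\in[0,\epsilon_1]$, of the difference of the two numbers in (ii). ∎

## 5. Rigidity

Let $X_s$ be the set of phases of the sheets of type $s$ at $E_0$, modulo $\sim$.

**Theorem 5.1.**

(a) Distinct sheets of the same type are not equivalent under $\sim$.

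(b) If $t\in X_s-X_s$, then $d't\sim0$ for some integer $1\le d'\le d(E_0)$.

We first describe the spectrum near a collision. Fix a large $M$, and then a small $\epsilon_1$. Given a collision $E_1$ on $a$, the pigeonhole principle gives $\epsilon\in[\epsilon_1,M^C\epsilon_1]$ such that no relation $\Theta_u(E_1)-\Theta_{u'}(E_1)=j\alpha+o(1/q)$ has $\epsilon q\le|j|\le M\epsilon q$.

Call a quantity *tiny* if it is $O(e^{-cM\epsilon q})$, with $c$ independent of $M$ and $\epsilon$. We take $\epsilon_1$ small enough that $M\epsilon\ll\epsilon_0$ and the errors in Proposition 4.3 are tiny.

We impose one more smallness condition on $\epsilon_1$. Consider the finitely many numbers $\tau=(\theta_u-\theta_{u'})-(\theta_w-\theta_{w'})$ with $s_u=s_{u'}$ and $s_w=s_{w'}$. Whenever $\tau=j\alpha+o(1/q)$ with $|j|\le M\epsilon q$, we require that $j=o(q)$, and that $\|\tau-j\alpha\|$ be either tiny or at least $e^{-o(q)}$.

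Let $\theta_0=\Theta_a(E_1)$ and $\mathbb D=\{|\theta-\theta_0|\le\delta/q\}$. Let $I$ be a $1/q$-window with ends near $\pm M\epsilon q/4$. For small $\delta$ and $\theta\in\mathbb D$, (4.1) shows that the eigenvalues of $H_{\theta,I}$ within $C\delta/q$ of $E_1$ lie within $o(1/q)$ of the lines through the collision. Their symmetric functions are holomorphic on $\mathbb D$.

On the real diameter, order these eigenvalues as $e_1<\dots<e_k$. By Lemma 2.3(ii), their eigenvectors decay outside $[-2\epsilon q,2\epsilon q]$. So (2.6) gives
$$e_{i+1}(\theta)-e_i(\theta)\ge e^{-C\epsilon q}.\tag{5.1}$$

On an annulus $|z-E_1|\asymp\delta/q$, the zeros in $\theta$ of $\det(H_{\theta,I}-z)$ split into groups according to slope. At a real $z$, each eigenvalue of a group takes the value $z$ at some real phase, and this accounts for all the zeros of the group. If $z\in K'$, Lemma 4.1 and Proposition 4.3 identify these zeros with the points $\Theta_u(z)-j\alpha$, up to tiny errors. In particular there is one eigenvalue for each line.

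The centred power sums of each group are therefore constant on $K'$, up to tiny errors. By the two-constants theorem, the same holds on a slightly smaller annulus. Thus near $\partial\mathbb D$ the eigenvalues are holomorphic. Those of equal slope are translates of each other in $\theta$, up to tiny errors. The same argument compares groups of equal slope in two different windows.

Let $t$ be the difference of representatives of two sheets of one type. A line $(u,j)$ is *$t$-matched* if $\theta_u+t$ represents a sheet of type $s_u$. Suppose some line through the collision is $t$-matched. Define the eigenvalues $e_i^+(\theta)$ in the same way for a window of $H_{\theta+t}$.

**Lemma 5.2.** Suppose $g\ge1$ lines are $t$-matched. There are a set $\mathcal M(t)$ of $g$ indices and a map $\pi$ such that $e_i-e^+_{\pi(i)}$ is tiny on the whole diameter for $i\in\mathcal M(t)$. At both ends of the diameter, these $e_i$ follow the $t$-matched lines.

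Moreover, there is a monic polynomial $Y(\theta,\cdot)$ of degree $g$, with coefficients holomorphic on $\mathbb D$ and real on the diameter. Up to tiny errors, its roots are these $e_i$ on the diameter and the matched eigenvalues on $\partial\mathbb D$.

*Proof.* Put $D_i=\prod_j(e_i-e_j^+)$. The coefficients of $\prod_i(T+D_i)$ are holomorphic and bounded on $\mathbb D$.

On $\partial\mathbb D$, a factor $e_i-e_j^+$ with different slopes is $(s-s'+o(1))(\theta-\theta_0)$. A factor with equal slopes is $(s+o(1))$ times a constant offset, up to a tiny error. So the $g$ matched $D_i$ are tiny there. The others have modulus at least $e^{-o(q)}$ and bounded winding number.

By the maximum principle, the coefficients of $T^0,\dots,T^{g-1}$ are tiny on $\mathbb D$. The coefficient $\sigma$ of $T^g$ has boundedly many zeros. Let $\varsigma=e^{-c_1M\epsilon q}$ with $c_1$ small. Outside the $\varsigma$-discs about these zeros, $|\sigma|\ge\varsigma^C$. There exactly $g$ of the $D_i$ are much smaller than $\varsigma^C$, and the product of the others is comparable to $\sigma$.

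For $1\le p\le g$, divide the coefficient of $T^{g-1}$ in $\sum_ie_i^p\prod_{j\ne i}(T+D_j)$ by $\sigma$. Outside the discs, this quotient is the $p$-th power sum of those $g$ eigenvalues, up to a tiny error. In particular it is bounded there. Subtract its Cauchy integral over the boundary of the union of the discs. The result is holomorphic on $\mathbb D$, and the correction is $O(\varsigma^{1/2})$ at distance $\varsigma^{1/2}$ from the zeros.

These corrected power sums define $Y$. By continuity, its roots are within a tiny distance of $g$ of the $e_i$ on the whole diameter. The corresponding $D_i$ are tiny. For large $M$, (5.1) and its analogue for the $e_i^+$ show that the indices and their partners cannot change along the diameter. ∎

At the right end of the diameter, the eigenvalues are ordered by increasing slope. At the left end they are ordered by decreasing slope.

**Proof of Theorem 5.1(a).** Suppose $a$ is equivalent to another sheet of the same type. By symmetry assume $s_a>0$. By (4.3) there is a sheet $e$ of negative type. Take the collision given by Lemma 4.4(i).

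Call a line through it *double* if a second line of the same slope passes through it. The line of $a$ is double, by Proposition 4.3. Let $\tau$ be the offset between two parallel lines, so that $e^{-o(q)}\le|\tau|=o(1/q)$. Lemma 5.2, with the same window twice, gives
$$e_i(\theta)=e_{\pi(i)}(\theta+\tau)+\text{tiny},\qquad i\in\mathcal M(\tau).$$
At either end of the diameter, the sign of the slope of $e_i$ is determined by the signs of $\tau$ and $\pi(i)-i$. So it is the same at both ends.

Consider the largest index in $\bigcup_\tau\mathcal M(\tau)$. At the right end it follows the double line of largest slope. At the left end it follows the double line of smallest slope. Hence all double lines have positive slope.

Now choose $\tau$ to be the offset between two adjacent lines of slope $s_a$, so that $\pi(i)=i+1$ for some $i$. By (5.1), the roots of $Y$ are real on the diameter. Each of them passes from below $E_1-c\delta/q$ to above $E_1+c\delta/q$.

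For $|E-E_1|<c\delta/q$, the function $Y(\cdot,E)$ has exactly $g$ zeros in $\mathbb D$. So each root takes each such real value exactly once, and its inverse function is increasing. The sum of the inverse functions is holomorphic in $E$, and Cauchy's estimate bounds its derivative. Therefore each root has derivative at least $c$ near $\theta_0$. It follows that
$$e_{i+1}(\theta)-e_i(\theta)\ge c|\tau|\ge e^{-o(q)}\qquad(|\theta-\theta_0|\le c\delta/q).$$

By the choice of the collision, some window of length $\asymp q$ about the position of $e$ contains only lines of slope $s_e$. It has a continuous eigenvalue $\lambda(\theta)$ that follows this slope. By Lemma 2.3(ii), $\lambda(\theta)$ is negligibly close to the spectrum of $H_{\theta,I}$. But $\lambda$ passes from above $e_{i+1}$ to below $e_i$, so it meets their midpoint. This is a contradiction. ∎

By (a) and (4.2), at most one line of each slope with position in $I$ passes through a collision.

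**Proof of Theorem 5.1(b).** Call a type $s$ *active* if $t\in X_s-X_s$.

*Step 1: there are at least two active types.* Suppose only $s$ is active. Choose a sheet $a$ of type $s$ and a representative of $t$ for which $a$ is $t$-matched. Take the collision and the numbers $x<x'$ of Lemma 4.4(ii). In Lemma 5.2 we have $g=1$, so $Y=z-y(\theta)$ with $y$ holomorphic on $\mathbb D$.

For $\theta\in\partial\mathbb D$, consider the eigenvalue following $a$. By (4.1), its short modes occur only at positions $o(q)$. By Lemma 2.3(i), its eigenvector decays from there at rate $L-o(1)$ in both directions. Then (2.3) and (2.5) give
$$\|A_{[-x,x]}\|,\ \|A_{[-x',x']}\|\le e^{o(q)}\quad\text{at }(y(\theta),\theta).\tag{5.2}$$
The tiny difference between $y$ and the eigenvalue is harmless for large $M$. By the maximum principle, (5.2) holds on all of $\mathbb D$.

Move the ends of $J=[-x',x']$ by $o(q)$ to make it a window. For real $\theta\in\mathbb D$, let $u_-$ and $u_+$ be the Dirichlet solutions at energy $y(\theta)$ started at its left and right ends. The two zones $x\le|j|\le x'$ contain no lines. By Lemma 2.3(ii), $|U_+(x)|\ge e^{cq}$ and $|U_-(-x)|\ge e^{cq}$. By (5.2), also $|U_-(x)|\ge e^{cq/2}$, while the Wronskian of $u_-$ and $u_+$ is at most $e^{o(q)}$. So the angle between $U_-(x)$ and $U_+(x)$ is negligible.

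Glue $u_-$ to the nearest multiple of $u_+$ at $x$. The residual lives on two adjacent sites and is negligible relative to the glued vector there. It is removed by a negligible real symmetric perturbation on those two sites, depending continuously on $\theta$.

We obtain a continuous family of Jacobi matrices, negligibly close to $H_{\theta,J}$, having $y(\theta)$ as an exact eigenvalue. Their eigenvalues are simple, so the rank of $y(\theta)$ is constant along the diameter. Comparing the two ends, the lines with $|j|\le x$ include as many with slope below $s$ as with slope above $s$. This contradicts Lemma 4.4(ii).

*Step 2.* Let $s_+>s_-$ be the largest and smallest active types. Put
$$Z_+=X_{s_+}\cap(X_{s_+}-t),\qquad Z_-=X_{s_-}\cap(X_{s_-}+t).$$
Both sets are nonempty. Given $a\in Z_+$ and $e\in Z_-$, take a collision of $a$ with $e$.

Consider the largest index in the union of the sets $\mathcal M(t')$ over $t'\sim\pm t$. At the right end it follows $a$, and at the left end it follows $e$. So $a$ and $e$ are matched by the same $t'$. If $t'\sim t$, then $e+t\in Z_-$. If $t'\sim-t$, then $a-t\in Z_+$.

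This holds for every pair $(a,e)$. Hence either $Z_+-t\subset Z_+$ or $Z_-+t\subset Z_-$. Each of these sets has at most $d(E_0)$ elements, so $t$ has order at most $d(E_0)$ modulo $\sim$. ∎

## 6. Pure point spectrum

We record two consequences of Theorem 5.1 at the energy $E_0$. Write $d=d(E_0)$.

**Lemma 6.1.** If $\theta$ and $\theta+k\alpha$ are roots and $|k|\le q$, then either $k=o(q)$ or $|k|\ge q/d-o(q)$.

*Proof.* The two roots have the same type, by $(S_n)$. By Theorem 5.1(b), $\|(d'k-j)\alpha\|=o(1/q)$ with $1\le d'\le d$ and $j=o(q)$. By (2.1), either $d'k=j$ or $|d'k-j|\ge q$. ∎

**Lemma 6.2.** Let $X=o(q)$. No real phase carries two orthonormal $\rho$-modes supported in $[-X,X]$ in either of the following cases:

(i) $\rho\le q^{-150}$;

(ii) $\rho=o(1/q)$ and $X\le kB(q^{-k})$ for a fixed $k$.

*Proof.* In case (i), the window of Lemma 4.1 has two eigenvalues within $2\rho$ of $E_0$. By $(S_n)$, they reach $E_0$ at phases within $C\rho$. This gives two states of one type. By Lemma 4.1(ii) they belong to distinct sheets, contrary to Theorem 5.1(a).

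In case (ii), enlarge $[-X,X]$ by at most $B(1/q)$ on each side to a $1/q$-window. By Lemma 3.2, all its eigenvalues within $1/q$ of $E_0$ have slope $s+o(1)$ for one type $s$. So two of them reach $E_0$ at phases $\theta_1,\theta_2$ with $\theta_1-\theta_2=o(1/q)$. Their eigenvectors are $q^{-999}$-modes.

If $|\theta_1-\theta_2|\le q^{-200}$, we are in case (i). Otherwise Lemma 4.1(i) gives two distinct equivalent sheets of type $s$, which is again impossible. ∎

**Proof of Theorem 1.3(2).** By Proposition 3.3, for a.e. $\theta$ the spectral measures on $\Sigma_+$ are carried by energies $E_0$ as in Section 4. Let $L=L(E_0)>d\beta$. By Schnol's theorem, it suffices to show that any nonzero solution with $|u(x)|\le C(1+|x|)$ decays exponentially.

The ultrafilter was arbitrary. So Lemma 6.2(i) gives $\epsilon>0$ such that, for all large $n$, no phase carries two orthonormal $q_n^{-150}$-modes in $[-2\epsilon q_n,2\epsilon q_n]$. Write $q=q_n$ and $Q=q_{n+1}$, and let $\epsilon q\le|x|\le\epsilon Q$. Put
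$$X=C_2(\ln Q+Qe^{-cq}),$$
where $c$ is the constant in the definition of $B$ and $C_2$ is large.

*Case 1: $|x|\ge X$.* Let $\rho=e^{-\delta|x|}$. Choosing $\delta$ small and then $C_2$ large, we have $B(\rho)\le|x|/10$ and $\rho\le Q^{-150}$. Suppose $|U(x)|\ge\rho$. Cutting $u$ at $\rho$-walls around $0$ and around $x$ gives two $\rho$-modes with disjoint supports in $[-2\epsilon Q,2\epsilon Q]$. This is impossible. So $|U(x)|\le e^{-\delta|x|}$.

*Case 2: $|x|<X$.* This occurs only when $\ln Q\asymp q$. Then $3X\le kB(Q^{-k})$ for a fixed $k$, and $X=o(Q)$. Call a site $y$ *$\delta$-singular* if
$$|U(y)|>e^{-\delta q}\max_{|y'-y|\le q}|U(y')|.$$
We claim that, for some $\delta>0$ and all large $n$ in this case, any two $\delta$-singular sites in $[-2X,2X]$ are within $\epsilon q/2$ of each other.

Otherwise there is a sequence of counterexamples with $\delta\to0$. Let $y$ be either of the two sites. By Lemma 2.3(i), $\theta+y\alpha$ is a root. By Lemma 6.1, a core of length $o(q)$ about $y$ is flanked by intervals $J_\pm$ of length $q/d-o(q)$ to which Lemma 2.3(i) applies.

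Keep $u$ on the core. On each of $J_\pm$, replace it by the solution with the same inner boundary value and zero outer boundary value. Extend by zero. The result decays exponentially away from the core, and it is a mode with precision
$$e^{-Lq/d+o(q)}=o(1/Q),$$
because $L>d\beta$. The modes coming from the two sites are asymptotically orthogonal. This contradicts Lemma 6.2(ii) at level $n+1$, and the claim follows.

The origin is $\delta$-singular for large $n$. So no site with $\epsilon q/2<|y|\le2X$ is $\delta$-singular. Starting from $x$, apply the resulting inequality $\lceil(|x|-\epsilon q/2)/q\rceil$ times. This gives $|U(x)|\le C|x|e^{-\delta|x|/2}$.

The ranges $\epsilon q_n\le|x|\le\epsilon q_{n+1}$ cover all large $|x|$. Hence $u$ decays exponentially. ∎

Since $d(E)\le\kappa(E)$, and the set in Theorem 1.2 is empty when $\beta=\infty$, Theorem 1.2 follows. ∎
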